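\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\e{\varepsilon}
\def\one{\mathbf{1}}
\numberwithin{equation}{section}

\begin{document}

\title{Homogenization at Most Scales \\ for Fully Nonlinear Parabolic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For fully nonlinear uniformly parabolic equations we prove that the homogenization error satisfies a Carleson packing condition, with constants that depend only on dimension and ellipticity. No periodicity, stationarity or convexity is assumed. For linear equations in nondivergence form, the distance from the fundamental solution to the Gaussians satisfies such a condition with the optimal exponent $2$.
\end{abstract}

\section{\bf Introduction}

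This paper asks how much of homogenization theory survives when nothing is assumed about the way the coefficients oscillate. We consider
\begin{equation}\label{eq}
\partial_t u=F(\nabla^2u,z),\qquad z=(x,t)\in\R^d\times\R,
\end{equation}
where $F(\cdot,z)$ is defined on the symmetric $d\times d$ matrices. These form a space of dimension $n=d(d+1)/2$, with operator norm $|M|$. We assume that for some $\mu\in(0,1]$,
\begin{equation}\label{ell}
\mu\operatorname{tr}N\le F(M+N,z)-F(M,z)\le\mu^{-1}\operatorname{tr}N\ \text{ for }N\ge0,\qquad |F(0,z)|\le1 .
\end{equation}
In order to have a comparison principle, we also assume that for some $L<\infty$,
\begin{equation}\label{lip}
|F(M,z)-F(M,z')|\le L(1+|M|)|z-z'| .
\end{equation}
None of our estimates depends on $L$. They therefore hold uniformly for operators that oscillate at any number of scales, and for regularizations of measurable operators.

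For divergence form operators whose coefficients $A(x/\e,t/\e^2)$ are periodic, Geng and Shen \cite{GS} proved that the fundamental solution differs from the homogenized one by at most $C\e/r$ times a Gaussian, where $r=\sqrt{t-s}$. A smooth periodic operator is thus close to a constant coefficient operator at all scales except those comparable to $\e$, and the errors are summable over dyadic scales. For fully nonlinear equations, homogenization was proved in periodic media by Evans \cite{E}, and in stationary ergodic media by Caffarelli, Souganidis and Wang \cite{CSW} and, in the parabolic case, by Lin \cite{L}. Error estimates are known under almost periodicity, quantitative mixing or finite range of dependence \cite{CS,L,AS,LS}. We will show that for (\ref{eq}) a power of the error is summable over scales, on average in $z$, without any such hypothesis.

To state this we attach an effective operator to each cylinder
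$D_r(z)=B(x,r)\times(t-r^2,t+r^2)$. Given $M$ and $\ell\in\R$, let $v_\ell$ solve the cell problem
\begin{equation}\label{cell}
\partial_tv_\ell+\ell=F(M+\nabla^2v_\ell,\cdot)\ \text{ in }D_r(z),\qquad v_\ell=0\ \text{ on }\partial_pD_r(z).
\end{equation}
There is exactly one $\ell$ with $\max v_\ell=-\min v_\ell$ (see Section 2). For this $\ell$ put
$$
F_{z,r}(M)=\ell,\qquad \beta(z,r;M)=r^{-2}\|v_\ell\|_\infty,\qquad \beta(z,r)=\sup_{|M|\le1}\beta(z,r;M).
$$
The operator $F_{z,r}$ has constant coefficients and satisfies (\ref{ell}) with the same $\mu$, and $\beta$ is the relative size of the correctors. For a function $b(z,r)\ge0$ we use the Carleson norm
$$
[\,b\,]=\sup_{z_0,\,R>0}\ \sum_{k=0}^\infty\fint_{D_R(z_0)}b(z,2^{-k}R)\,dz .
$$
It dominates the usual Carleson norm of the measure $b\,dz\,dr/r$. We also let $N_\delta(z,R)$ be the number of $\delta$-jumps of the effective operator. This is the supremum of all $m$ for which there are integers $0\le k_1<k_1'\le k_2<\dots\le k_m<k_m'$ with
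$$
\sup_{|M|\le1}\big|F_{z,2^{-k_i}R}(M)-F_{z,2^{-k_i'}R}(M)\big|>\delta\qquad\text{for }1\le i\le m.
$$
The first result concerns the correctors and the effective operators.

\begin{thm}\label{T1}
Let $F$ satisfy (\ref{ell}) and (\ref{lip}). Then for $0<\delta\le1$ and $|M|\le1$,
\begin{equation}\label{pack}
\big[\,\one_{\{\beta(\cdot,\cdot;M)>\delta\}}\big]\le C\delta^{-d-2}\log(2/\delta),\qquad
\big[\,\one_{\{\beta>\delta\}}\big]\le C\delta^{-n-d-2}\log(2/\delta),
\end{equation}
and for every cylinder $D_R(z_0)$,
\begin{equation}\label{jump}
\fint_{D_R(z_0)}N_\delta(z,R)\,dz\le C\delta^{-n-3d-7},
\end{equation}
where $C$ depends only on $d$ and $\mu$. In particular, $[\beta^q]$ is bounded uniformly in $F$ for $q>n+d+2$. If $\mu\le1/2$, there is no such bound for $q<n$.
\end{thm}

The critical exponent is thus $d^2/2+O(d)$. We do not determine its exact value.

Our main theorem treats all solutions at once. For $g\in C^\infty(\R^{d+1})$, let $u_g$ solve (\ref{eq}) in $D_r(z)$ and let $\bar u_g$ solve $\partial_t\bar u=F_{z,r}(\nabla^2\bar u)$ there, both with the values $g$ on $\partial_pD_r(z)$. The homogenization error of the cylinder is
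$$
\alpha(z,r)=r^{-2}\sup\big\{\|u_g-\bar u_g\|_{L^\infty(D_r(z))}:\ |\nabla^2g|+|\partial_tg|\le1\big\}.
$$

\begin{thm}\label{T2}
There is an exponent $q<\infty$, depending only on $d$, such that for every $F$ satisfying (\ref{ell}) and (\ref{lip}) and every cylinder $D_R(z_0)$,
\begin{equation}\label{main}
\sum_{k=0}^\infty\fint_{D_R(z_0)}\alpha(z,2^{-k}R)^q\,dz\le C,
\end{equation}
where $C$ depends only on $d$ and $\mu$.
\end{thm}

Hence, among any $C\delta^{-q-1}$ dyadic scales below $R$, there is one at which the equation homogenizes with error at most $\delta$ around all but a fraction $\delta$ of the points of $D_R(z_0)$. The exceptional cylinders depend on the equation and not on the solution. The example in Section 4 shows that necessarily $q\ge n$.

For linear equations we obtain the optimal exponent. Let $F(M,z)=A(z):M$, where $A$ is symmetric and Lipschitz with $\mu I\le A\le\mu^{-1}I$, and let $\Gamma_A(x,t;y,s)$ be the fundamental solution. In nondivergence form the pointwise size of $\Gamma_A$ is governed by an adjoint solution in the variables $(y,s)$ \cite{Es}, which oscillates even in the periodic case. We therefore measure the distance to the Gaussians in the Kantorovich metric:
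$$
\gamma(z,r)=\frac1r\,\inf_{\bar A}\ \sup_{\|\nabla g\|_\infty\le1}\Big|\int_{\R^d}(\Gamma_A-\Gamma_{\bar A})(x,t;y,t-r^2)\,g(y)\,dy\Big|,
$$
where $\bar A$ runs over the constant symmetric matrices with $\mu I\le\bar A\le\mu^{-1}I$.

\begin{thm}\label{T3}
For every such $A$ and every cylinder $D_R(z_0)$,
\begin{equation}\label{lin}
\int_0^R\fint_{D_R(z_0)}\gamma(z,r)^2\,dz\,\frac{dr}r\le C,
\end{equation}
where $C$ depends only on $d$ and $\mu$. If $\mu\le1/2$, the exponent $2$ cannot be lowered.
\end{thm}

These theorems give a quantitative form of stochastic homogenization that holds in all stationary media.

\begin{cor}\label{C1}
Let $F$ be a random operator that satisfies (\ref{ell}) and (\ref{lip}) almost surely, and whose law is invariant under the translations of $\R^{d+1}$. Then, for some $q=q(d)$ and all $0<\delta\le1$,
$$
\E\sum_{k\in\mathbb Z}\big(\alpha(0,2^k)^q+\beta(0,2^k)^q\big)\le C,\qquad
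\E\,\sup_{m\in\mathbb Z}N_\delta(0,2^m)\le C\delta^{-q},
$$
where $C$ depends only on $d$ and $\mu$. In the linear case, $\int_0^\infty\E\,\gamma(0,r)^2\,dr/r\le C$.
\end{cor}

In particular, almost surely the error tends to zero and $F_{0,2^k}$ converges as $k\to\infty$, which is the substance of the qualitative theorem in \cite{L}. No rate of convergence can hold for all stationary laws, since this class is invariant under dilations. Corollary \ref{C1} substitutes for a rate, as the upcrossing inequalities of Bishop \cite{B} and Hochman \cite{H} do in ergodic theory. The form of (\ref{main}) and (\ref{lin}) is modeled on Dorronsoro's theorem for Lipschitz functions \cite{D} and on the geometric lemmas of quantitative rectifiability \cite{DS}. For linear operators in divergence form, the Carleson estimate behind the Kato square root theorem \cite{AHLMT,AEN} may be read as a related bound for approximate correctors. As far as we know, our results are new even when $F$ is independent of $t$.

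Let us outline the proofs. For each level $\ell$ we consider the points at which a supersolution of the cell equation has a minimum over a cylinder of radius $r$, and those at which a subsolution has a maximum. Both sets decrease as $r$ grows. If $\beta(z,r;M)>\delta$, the Alexandrov--Bakelman--Pucci (ABP) estimate shows that both sets, taken at a radius somewhat below $r$, fill a definite part of $D_r(z)$. At a radius somewhat above $r$, the weak Harnack inequality prevents them from both meeting $D_r(z)$. So a definite part of $D_r(z)$ leaves one of the sets near the scale $r$. A point can leave only once, and this gives (\ref{pack}). The monotonicity of contact sets was used in \cite{CSW}, and their separation in \cite{CS,L}, in each case for obstacle problems. Here a deterministic count replaces the ergodic theorem and the mixing hypotheses of those papers.

Theorem \ref{T2} follows by a quantitative perturbed test function argument in the spirit of \cite{CS}. Since Theorem \ref{T1} supplies correctors at many consecutive scales, we need no regularity theory for the effective equation. This is why $q$ does not depend on $\mu$. For Theorem \ref{T3} we apply Plancherel's theorem to the coefficient along a path of the diffusion, and pass to Lebesgue measure by Harnack's inequality and a stopping time argument.

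Throughout, $\nabla$ is the gradient in $x$, and $Q_r(z)=B(x,r)\times(t-r^2,t)$ is the lower half of $D_r(z)$. The parabolic distance is $\max(|x-x'|,|t-t'|^{1/2})$, while $|z-z'|$ is Euclidean. A dyadic cube of side $2^{-k}$ is a set $2^{-k}(a+[0,1)^d)\times4^{-k}(b+[0,1))$ with $(a,b)\in\mathbb Z^{d+1}$. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $d$ and $\mu$.

\section{\bf Preliminaries}

Solutions, subsolutions and supersolutions are understood in the viscosity sense and are continuous up to the boundary. Under (\ref{ell}) and (\ref{lip}) the comparison principle holds, and the Dirichlet problem in a cylinder has a unique solution, which depends continuously on the operator and the data \cite{IL,CIL}. In particular, the quantities defined in Section 1 are measurable. Our hypotheses are invariant under translations, parabolic dilations and the reflection $F(M,z)\mapsto-F(-M,z)$, which exchanges subsolutions and supersolutions.

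Let $\mathcal P^-(M)=\min\{A:M:\ \mu I\le A\le\mu^{-1}I\}$. We use two classical estimates for functions satisfying $\partial_tw-\mathcal P^-(\nabla^2w)\ge-H$, where $H\ge0$ is a constant; see \cite{W,IS}.

\smallskip
\noindent{\it ABP estimate.} Suppose the inequality holds in $D_1=D_1(0)$ and $w\ge0$ on $\partial_pD_1$. Let $\mathcal C(w)$ be the set of $z\in D_1$ such that $w(z)\le0$ and, for some $p\in\R^d$, one has $w(y,s)\ge w(z)+p\cdot(y-x)$ for all $(y,s)\in D_1$ with $s\le t$. Then
\begin{equation}\label{abp}
-\min w\le CH\,|\mathcal C(w)|^{1/(d+1)} .
\end{equation}

\noindent{\it Weak Harnack inequality.} Suppose the inequality holds in $Q_{4\rho}(z)$ and $w\ge0$ there. Then for some $\sigma=\sigma(d,\mu)\in(0,1)$,
\begin{equation}\label{wh}
\Big(\fint_{B(x,2\rho)\times(t-3\rho^2,\,t-\rho^2)}w^\sigma\Big)^{1/\sigma}\le C\big(w(z)+H\rho^2\big).
\end{equation}

Fix $M$. We call $v$ an {\it $\ell$-supersolution} if $\partial_tv+\ell\ge F(M+\nabla^2v,\cdot)$, and define $\ell$-subsolutions and $\ell$-solutions in the same way. Adding an affine function of $x$ preserves these properties.

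We need two barriers. First, if $v$ is an $\ell$-solution in $D_1$ that vanishes on $\partial_pD_1$, and $|F(M,\cdot)-\ell|\le H$, then comparison with $\pm CH(1-|x|^2)$ and $\pm H(t+1)$ gives
\begin{equation}\label{bar}
|v|\le CH\varrho,\qquad\text{where }\ \varrho(x,t)=\min(1-|x|,\,t+1).
\end{equation}
Second, let $h(x,t)=c(1-|x|^2)(t+1)$, with $c$ so small that $|\partial_th|+d\mu^{-1}|\nabla^2h|\le1$ in $D_1$. Put $h_{z,r}(y,s)=r^2h((y-x)/r,(s-t)/r^2)$. This function vanishes on $\partial_pD_r(z)$, is positive in the rest of $\overline{D_r(z)}$, and is at least $cr^2$ in $D_{r/2}(z)$. For $\kappa\ge0$, (\ref{ell}) shows that in any subcylinder of $D_r(z)$,
\begin{equation}\label{bump}
\begin{aligned}
v\text{ is an $\ell$-supersolution}&\ \Longrightarrow\ v-\kappa h_{z,r}\text{ is an $(\ell+\kappa)$-supersolution},\\
w\text{ is an $\ell$-subsolution}&\ \Longrightarrow\ w+\kappa h_{z,r}\text{ is an $(\ell-\kappa)$-subsolution}.
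\end{aligned}
\end{equation}

\begin{lemma}\label{L-cell}
The solutions of (\ref{cell}) satisfy
\begin{equation}\label{mono}
\kappa h_{z,r}\le v_\ell-v_{\ell+\kappa}\le2\kappa r^2\qquad\text{for }\kappa\ge0 .
\end{equation}
The operator $F_{z,r}$ is well defined and satisfies (\ref{ell}). Moreover, $\beta(z,r)\le C$ and $|\beta(z,r;M)-\beta(z,r;M')|\le C|M-M'|$.
\end{lemma}

\begin{proof}
To get (\ref{mono}), compare $v_{\ell+\kappa}(y,s)$ with $v_\ell-\kappa h_{z,r}$ and with $v_\ell-\kappa(s-t+r^2)$. Hence $\Phi(\ell)=\max v_\ell+\min v_\ell$ is continuous and nonincreasing. If $H=\sup|F(M,\cdot)|$, then $v_H\le0\le v_{-H}$, so $\Phi$ has a zero $\ell\in[-H,H]$. At any zero, either $v_\ell\equiv0$ or $\min v_\ell<0$. In both cases the minimum is attained at a point where $h_{z,r}>0$, so (\ref{mono}) gives $\Phi(\ell+\kappa)<0$ for $\kappa>0$. The zero is therefore unique. By monotonicity it minimizes $\|v_\ell\|_\infty$, and (\ref{bar}) gives $\beta\le C$.

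Now display the dependence on $M$. For $N\ge0$, comparison gives
$$
v_{M+N,\ \ell+\mu^{-1}\operatorname{tr}N}\le v_{M,\ell}\le v_{M+N,\ \ell+\mu\operatorname{tr}N}.
$$
Taking $\ell=F_{z,r}(M)$ we obtain (\ref{ell}) for $F_{z,r}$. Likewise $v_{M,\ell+\kappa}\le v_{M',\ell}\le v_{M,\ell-\kappa}$ with $\kappa=d\mu^{-1}|M-M'|$. Thus $\beta(z,r;M')\le\beta(z,r;M)+2\kappa$ by (\ref{mono}).
\end{proof}

If $F$ does not depend on $z$, then $F_{z,r}=F$ and $\beta=0$. The next lemma is the perturbed test function method at a fixed scale.

\begin{lemma}\label{L-test}
Let $M$ and $\ell$ be arbitrary, and let $Q_\rho(z')\subset D_r(z)$. If $w\le0$ is an $\ell$-subsolution in $Q_\rho(z')$ with $w(z')\ge-\e\rho^2$, then
$$
\ell-F_{z,r}(M)\le C\e+C(r/\rho)^2\beta(z,r;M).
$$
If $w\ge0$ is an $\ell$-supersolution with $w(z')\le\e\rho^2$, the same bound holds for $F_{z,r}(M)-\ell$. In particular, if $D_\rho(z')\subset D_r(z)$, then
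\begin{equation}\label{cons}
|F_{z',\rho}(M)-F_{z,r}(M)|\le C\beta(z',\rho;M)+C(r/\rho)^2\beta(z,r;M).
\end{equation}
\end{lemma}

\begin{proof}
Suppose $\kappa=\ell-F_{z,r}(M)>0$, and let $v$ solve (\ref{cell}) at the level $F_{z,r}(M)$. By (\ref{bump}) and comparison, $w+\kappa h_{z',\rho}\le v+\|v\|_\infty$ in $\overline{Q_\rho(z')}$. At $z'$ this gives $c\kappa\rho^2\le\e\rho^2+2r^2\beta(z,r;M)$. The second assertion follows by reflection. For (\ref{cons}) take $w=v'\mp\|v'\|_\infty$, where $v'$ solves the cell problem in $D_\rho(z')$ at the level $F_{z',\rho}(M)$.
\end{proof}

\section{\bf Contact sets}

In this section $|M|\le1$, and all levels lie in a bounded interval determined by $d$ and $\mu$. Let $E_r^-(\ell)$ be the closure of the set of points $z$ for which there is an $\ell$-supersolution $v$ in $Q_r(z)$ with $v\ge v(z)=0$. Let $E_r^+(\ell)$ be the closure of the set of points $z$ for which there is an $\ell$-subsolution $w$ in $Q_r(z)$ with $w\le w(z)=0$. Clearly
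\begin{equation}\label{nest}
E^\pm_r(\ell)\subset E^\pm_{r'}(\ell)\qquad\text{if }r'\le r.
\end{equation}

\begin{lemma}\label{L-big}
Let $0<\delta\le1$ and let $v_\ell$ solve (\ref{cell}). If $\min v_\ell\le-\delta r^2$, then
$$
|E^-_{c_0\delta r}(\ell)\cap D_r(z)|\ge c_0\delta^{d+1}|D_r(z)|,
$$
where $c_0=c_0(d,\mu)>0$. If $\max v_\ell\ge\delta r^2$, the same holds for $E^+$.
\end{lemma}

\begin{proof}
By scaling and reflection it suffices to prove the first assertion in $D_1$. By (\ref{abp}), the set $\mathcal C=\mathcal C(v_\ell+\delta/2)$ has measure at least $c\delta^{d+1}$. If $z'\in\mathcal C$, then $v_\ell(z')\le-\delta/2$, so $\varrho(z')\ge c\delta$ by (\ref{bar}). Hence $Q_{c_0\delta}(z')\subset D_1$. Subtracting from $v_\ell$ its supporting affine function at $z'$ shows that $z'\in E^-_{c_0\delta}(\ell)$.
\end{proof}

\begin{lemma}\label{L-sep}
For $0<\delta\le1$, the parabolic distance between $E_r^-(\ell-\delta)$ and $E_r^+(\ell+\delta)$ is at least $c_1\sqrt\delta\,r$, where $c_1=c_1(d,\mu)>0$.
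\end{lemma}

\begin{proof}
We may take $r=1$ and work with the sets before closure. Let $v\ge v(z_1)=0$ be an $(\ell-\delta)$-supersolution in $Q_1(z_1)$, and let $w\le w(z_2)=0$ be an $(\ell+\delta)$-subsolution in $Q_1(z_2)$. Suppose that the distance between $z_1$ and $z_2$ is at most $\rho$, where $0<\rho\le1/8$. Let $z_*=(x_*,t_*)$ be the one of the two points with the smaller time.

Both functions are defined in $Q_{1/2}(z_*)$. By (\ref{bump}) and comparison, $w+2\delta h_{z_*,1/2}\le v$ there. Thus $v-w\ge c\delta$ in $Q_{1/4}(z_*)$, and in particular in
$$
S=B(x_*,\rho)\times(t_*-2\rho^2,\,t_*-\rho^2).
$$
On the other hand, $S\subset B(x_i,2\rho)\times(t_i-3\rho^2,t_i-\rho^2)$ for $i=1,2$. We apply (\ref{wh}) to $v$ at $z_1$ and to $-w$ at $z_2$, with $H=C$, and obtain $\fint_S(v-w)^\sigma\le C\rho^{2\sigma}$. Therefore $\delta\le C\rho^2$.
\end{proof}

\section{\bf Proof of Theorem \ref{T1}}

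\begin{proof}[\bf Proof of (\ref{pack})]
Fix $|M|\le1$ and suppose that $\beta(z,r;M)>5\delta$. Choose $\ell\in\delta\mathbb Z$ with $|\ell-F_{z,r}(M)|\le\delta$. Since $|F_{z,r}(M)|\le C$, at most $C/\delta$ levels occur. By (\ref{mono}),
$$
\min v_{\ell-\delta}\le-\delta r^2\qquad\text{and}\qquad\max v_{\ell+\delta}\ge\delta r^2 .
$$
Write $E_s^\pm=E_s^\pm(\ell\pm\delta)$. By Lemma \ref{L-big}, each of the two sets $E^\pm_{c_0\delta r}$ has density at least $c_0\delta^{d+1}$ in $D_r(z)$. Let $\lambda=3/(c_1\sqrt\delta)$. The cylinder $D_r(z)$ has parabolic diameter $2r$, so by Lemma \ref{L-sep} it is disjoint from one of the sets $E^\pm_{\lambda r}$. It follows that
$$
G_r(\ell)=\big(E^-_{c_0\delta r}\setminus E^-_{\lambda r}\big)\cup\big(E^+_{c_0\delta r}\setminus E^+_{\lambda r}\big)
$$
has density at least $c_0\delta^{d+1}$ in $D_r(z)$. We have shown that
$$
\one_{\{\beta(z,r;M)>5\delta\}}\le C\delta^{-d-1}\sum_\ell\fint_{D_r(z)}\one_{G_r(\ell)} .
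$$
Take $r=r_k=2^{-k}R$, integrate over $D_R(z_0)$ and sum in $k$. By Fubini's theorem,
$$
\sum_{k\ge0}\big|\{z\in D_R(z_0):\beta(z,r_k;M)>5\delta\}\big|
\le C\delta^{-d-1}\sum_\ell\int_{D_{2R}(z_0)}\sum_{k\ge0}\one_{G_{r_k}(\ell)} .
$$
By (\ref{nest}), a point belongs to $G_{r_k}(\ell)$ for at most $C\log(2/\delta)$ values of $k$. This proves the first estimate in (\ref{pack}). Since $\beta$ is Lipschitz in $M$, the second follows by summing the first over a $c\delta$-net of $\{|M|\le1\}$ with at most $C\delta^{-n}$ points.
\end{proof}

\begin{proof}[\bf Proof of (\ref{jump})]
Let $z_0=0$, $R=1$ and $r_k=2^{-k}$, and fix $|M|\le1$ and $\ell\in\delta\mathbb Z$ with $|\ell|\le C$. Put $s_k=2^{-m_0}r_k$, where $m_0$ is the least integer with $2^{m_0}\ge\sqrt d+2$. Let $K_k(z)$ be the dyadic cube of side $s_k$ that contains $z$. Call $k$ {\it good} for $z$ if $\beta(z,r_k;M)\le c_*\delta^3$, where $c_*$ is small.

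Suppose that $k$ is good and $F_{z,r_k}(M)\le\ell-\delta$. Let $v$ solve the cell problem in $D_{r_k}(z)$ at the level $F_{z,r_k}(M)$, and take a cylinder $D_{s_k/2}(z')\subset K_k(z)$. By (\ref{bump}), the solution of the cell problem at level $\ell$ in this smaller cylinder lies below $v+\|v\|_\infty-\delta h_{z',s_k/2}$. Its value at $z'$ is thus at most $-c\delta s_k^2$. Lemma \ref{L-big} gives $c_2\in(0,1)$, independent of $c_*$, such that
$$
p_k(z):=\frac{|E^-_{c_2\delta s_k}(\ell)\cap K_k(z)|}{|K_k(z)|}\ge c_2\delta^{d+1}.
$$
Suppose instead that $k$ is good and $F_{z,r_k}(M)\ge\ell+\delta$. If $E^-_{c_2\delta s_k}(\ell)$ met $K_k(z)$, Lemma \ref{L-test} with $\rho=c_2\delta s_k$ would give $\delta\le C(c_2\delta)^{-2}c_*\delta^3$. This is false for small $c_*$, so $p_k(z)=0$.

By (\ref{nest}), $(p_k)_{k\ge0}$ is a dyadic submartingale with values in $[0,1]$ on each cube of side $s_0$. Doob's upcrossing inequality shows that on average it crosses $[0,c_2\delta^{d+1}]$ at most $C\delta^{-d-1}$ times, in either direction. A jump of $F_{z,r_k}(M)$ by more than $3\delta$ between two good indices produces such a crossing for one of $C/\delta$ levels $\ell$. The number of remaining jumps is at most twice the number of indices that are not good. By (\ref{pack}), its average over $D_1$ is at most $C\delta^{-3d-7}$. Finally, a $4\delta$-jump in the supremum over $|M|\le1$ is a $3\delta$-jump at some point of a $c\delta$-net. Summing over the net gives (\ref{jump}).
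\end{proof}

\begin{proof}[\bf The lower bound for $q$]
For small $\delta$, choose $m\ge c\delta^{-n}$ matrices $M_i$ with $|M_i|\le1/(8d)$ and mutual distances at least $4\delta$. Set
$$
F(M,z)=\operatorname{tr}M+\sum_{i=1}^m\big(\delta-\tfrac12|M-M_i|\big)_+\cos(2^ix_1).
$$
At most one term of the sum is nonzero for each $M$, so (\ref{ell}) holds with $\mu=1/2$. Condition (\ref{lip}) is clear. Let $\rho=2^{-i}$. Every cylinder $D_{8\rho}(z)$ contains a cylinder $Q_\rho(z')$ on which $F(M_i,\cdot)\ge\operatorname{tr}M_i+\delta/2$, and another on which $F(M_i,\cdot)\le\operatorname{tr}M_i-\delta/2$. Applying Lemma \ref{L-test} to $w=0$ in both gives $\beta(z,8\rho;M_i)\ge c\delta$. Hence $[\beta^q]\ge c\delta^{q-n}$, which is unbounded for $q<n$. The data $g(y,s)=\frac12y\cdot M_iy+F_{z,8\rho}(M_i)s$ show that $\alpha(z,8\rho)\ge\beta(z,8\rho;M_i)$, so the same is true of $[\alpha^q]$.
\end{proof}

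\section{\bf Proof of Theorem \ref{T2}}

We begin with a quantitative form of Alexandrov's theorem. In this lemma, balls and derivatives $D$ are those of Euclidean space $\R^{d+1}$, and constants depend only on $d$.

\begin{lemma}\label{L-alex}
There is $p=p(d)\ge1$ with the following property. Let $0<\eta\le1/2$ and let $k\ge0$ be an integer. Suppose that $|\varphi|\le1/\eta$ and that $\varphi-|z|^2/(2\eta)$ is concave in $B(0,6)$. Then for all $z\in B(0,2)$ outside a set of measure at most $\eta$, there are an integer $j\in[k,k+\eta^{-p}]$ and a polynomial $P$ of degree at most two such that
$$
|D^2P|\le\eta^{-p},\qquad|\varphi-P|\le\eta\,4^{-j}\ \text{ in }B(z,2^{-j}).
$$
\end{lemma}

\begin{proof}
It suffices to approximate the convex function $\psi=|z|^2/(2\eta)-\varphi$. The restriction $\nu$ of the measure $D^2\psi$ to $B(0,5)$ has total variation at most $C/\eta$. Let $\zeta\ge0$ be an even smooth mollifier supported in the unit ball, with $L^1$-normalized dilates $\zeta_\rho$. For $0<\theta<1/2$ and $\rho=2^{-j}$, put
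$$
\Delta_j(z)^2=\fint_{|y|<2}\big|\nu*\zeta_{\theta\rho}(z+\rho y)-\nu*\zeta_\rho(z)\big|^2\,dy .
$$
The kernels $\zeta_\theta(\cdot+y)-\zeta$ have mean zero, support in $B(0,3)$ and $C^1$ norm at most $\theta^{-C}$. Thus $(\sum_j\Delta_j^2)^{1/2}$ is a Littlewood--Paley square function of $\nu$. By vector-valued Calder\'on--Zygmund theory \cite{S}, it is of weak type $(1,1)$ on measures, with norm at most $\theta^{-C}$. Consequently, outside a set of measure $\eta$,
$$
\Big(\sum_{j\ge0}\Delta_j(z)^2\Big)^{1/2}\le\theta^{-C}\eta^{-2}
\qquad\text{and}\qquad
\sup_{s>0}\frac{|\nu|(B(z,s))}{s^{d+1}}\le C\eta^{-2}.
$$
For such $z$ there is $j\in[k,k+\theta^{-2C-4}]$ with $\Delta_j(z)\le\theta^2\eta^{-2}$.

Let $\rho=2^{-j}$. Two applications of Poincar\'e's inequality give a polynomial $P$ with $D^2P=\nu*\zeta_\rho(z)$ such that the average of $|\psi*\zeta_{\theta\rho}-P|$ over $B(z,2\rho)$ is at most $C\rho^2\Delta_j(z)$. Since $\zeta$ is even, the average of $|\psi-\psi*\zeta_{\theta\rho}|$ is at most $C\theta^2\rho^{1-d}|\nu|(B(z,3\rho))$. So $|D^2P|\le C\eta^{-2}$, and $f(y)=\rho^{-2}(\psi-P)(z+\rho y)$ satisfies
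$$
\|f\|_{L^1(B(0,2))}\le C\theta^2\eta^{-2},\qquad D^2f\ge-C\eta^{-2}I .
$$
The absolute value of a convex function at the center of a ball is at most $C$ times its average absolute value over the ball. Apply this to $f+C\eta^{-2}|\cdot-y|^2$ in $B(y,s)$, where $|y|<1$ and $s\le1$. We get
$$
|f(y)|\le C\eta^{-2}\big(\theta^2s^{-d-1}+s^2\big).
$$
This is at most $\eta$ if $s=c\eta^2$ and $\theta=s^{(d+3)/2}$.
\end{proof}

For $\Lambda\ge1$, let $b_\Lambda(z,r)=1$ if $\sup_{|M|\le\Lambda}\beta(z,r;M)>1/\Lambda$, and $b_\Lambda(z,r)=0$ otherwise. The operator $\Lambda^{-1}F(\Lambda M,z)$ satisfies (\ref{ell}) and (\ref{lip}). Applying (\ref{pack}) to it with $\delta=\Lambda^{-2}$, we find
\begin{equation}\label{bL}
[\,b_\Lambda]\le C\Lambda^{2(n+d+3)}.
\end{equation}

\begin{lemma}\label{L-comp}
There are $p_1=p_1(d)$ and $\delta_0=\delta_0(d,\mu)>0$ with the following property. If $0<\delta\le\delta_0$, $\Lambda=\delta^{-p_1}$ and
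\begin{equation}\label{hyp}
b_\Lambda(0,1)=0,\qquad\sum_{0\le j\le\Lambda}\int_{D_1}b_\Lambda(z,2^{-j})\,dz\le\frac1\Lambda,
\end{equation}
then $\alpha(0,1)\le\delta$.
\end{lemma}

\begin{proof}
Write $\bar F=F_{0,1}$, and suppose that $\alpha(0,1)>\delta$. By reflection we may assume that $\max(u-\bar u)>\delta$, where $u=u_g$ and $\bar u=\bar u_g$ for some admissible $g$. We continue $\bar u$ to $D'=B(0,1)\times(-1,2)$ by solving the same problem there. After subtracting an affine function of $x$ from $g$, $u$ and $\bar u$, we have $|g|+|\nabla g|\le C$ in $D'$. The barriers used for (\ref{bar}) give $|u-g|\le C\varrho$ in $D_1$ and $|\bar u-g|\le C\varrho$ in $D'$.

\smallskip
{\it Step 1: many contact points.} Define the inf-convolution
$$
\varphi(z)=\min_{z'\in\overline{D'}}\Big\{\bar u(z')+\frac{|z-z'|^2}{2\delta^4}\Big\},\qquad z\in\R^{d+1}.
$$
For $z\in\overline{D_1}$ we have $\varphi(z)\le\bar u(z)$, and any minimizer satisfies $|z-z'|\le C\delta^2$. Hence $u-\varphi\le C(\varrho+\delta^2)$ in $D_1$. Where $\varrho>C\delta^2$ the minimizers lie in the open set $D'$. Since $\bar F$ is translation invariant, $\varphi$ is a supersolution of $\partial_t\varphi=\bar F(\nabla^2\varphi)$ in that part of $D_1$. Let
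$$
w=\varphi-u+\frac\delta2+\frac\delta8(t+1).
$$
Then $w>0$ where $\varrho\le c\delta$, and $\min w\le-\delta/4$. At each point of $D_1$, $\varphi$ is touched from above by a quadratic polynomial whose derivatives at that point are at most $C\delta^{-4}$. Since $u$ solves (\ref{eq}), it follows that $\partial_tw-\mathcal P^-(\nabla^2w)\ge-C\delta^{-4}$. By (\ref{abp}), if $\delta_0$ is small,
$$
|\mathcal C(w)|\ge c\delta^{5(d+1)}>3\eta,\qquad\text{where }\eta=\delta^{5d+6}.
$$

{\it Step 2: choice of a point and a scale.} Let $p$ be given by Lemma \ref{L-alex}, and choose $k$ with $\eta^{p+1}/2<2^{-k}\le\eta^{p+1}$. Choose $p_1=p_1(d)$ so large that
\begin{equation}\label{Lam}
4^k+\eta^{-p}+1\le\eta\Lambda .
\end{equation}
We remove three sets from $\mathcal C(w)$: the exceptional set of Lemma \ref{L-alex} for $\varphi$; the strip $t\ge1-4^{-k}$; and the set where $b_\Lambda(\cdot,2^{-j})=1$ for some $0\le j\le\Lambda$. Each has measure at most $\eta$ in $D_1$, so some point $z=(x,t)$ remains. Since $\varrho(z)\ge c\delta$, the cylinder $D_{2^{-k}}(z)$ lies in the part of $D_1$ where $\varphi$ is a supersolution.

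Let $j$ and $P$ be given by Lemma \ref{L-alex} at $z$. Put $\rho=2^{-j-1}$, $M=\nabla^2P$, $\ell=\partial_tP(z)$ and $\widetilde P(y,s)=P(y,t)+\ell(s-t)$. Then $|M|\le\Lambda$, and $|P-\widetilde P|\le C\eta^{-p}\rho^3$ in $Q_\rho(z)$. Therefore
\begin{equation}\label{close}
|\varphi-\widetilde P|\le C\eta\rho^2\qquad\text{in }\overline{Q_\rho(z)}.
\end{equation}

{\it Step 3: contradiction.} The function $\varphi-\widetilde P$ is an $\ell$-supersolution for $\bar F$ and $M$. By (\ref{close}) and Lemma \ref{L-test}, applied to $\bar F$,
$$
\ell\ge\bar F(M)-C\eta .
$$
Since $z\in\mathcal C(w)$, there is an affine function $a(y)$ such that $\varphi-u+\delta s/8\ge a(y)$ for $(y,s)\in\overline{Q_\rho(z)}$, with equality at $z$. Thus $U=u-\widetilde P-\delta s/8+a$ satisfies $U\le C\eta\rho^2$ and $U(z)\ge-C\eta\rho^2$. It is an $(\ell+\delta/8)$-solution for $F$ and $M$. As $b_\Lambda(z,\rho)=0$, Lemma \ref{L-test} gives
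$$
\ell+\delta/8\le F_{z,\rho}(M)+C\eta .
$$
Finally, apply (\ref{cons}) along the chain $D_1\supset D_{2^{-k}}(z)\supset D_{2^{-k-1}}(z)\supset\dots\supset D_\rho(z)$. By (\ref{hyp}), the choice of $z$ and (\ref{Lam}),
$$
|F_{z,\rho}(M)-\bar F(M)|\le C(4^k+\eta^{-p}+1)/\Lambda\le C\eta .
$$
The last three estimates give $\delta\le C\eta$, which is false for small $\delta_0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
Let $\delta\le\delta_0$ and $\Lambda=\delta^{-p_1}$. By Lemma \ref{L-comp} and scaling,
$$
\one_{\{\alpha(z,r)>\delta\}}\le b_\Lambda(z,r)+C\Lambda\sum_{0\le j\le\Lambda}\fint_{D_r(z)}b_\Lambda(z',2^{-j}r)\,dz' .
$$
Fubini's theorem and (\ref{bL}) yield
$$
\big[\one_{\{\alpha>\delta\}}\big]\le C\Lambda^2[\,b_\Lambda]\le C\delta^{-2p_1(n+d+4)}.
$$
Since $\alpha\le C$, summing over dyadic values of $\delta$ gives (\ref{main}) with $q=2p_1(n+d+4)+1$.
\end{proof}

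\section{\bf A square function along the diffusion}

From now on $F(M,z)=A(z):M$. Under $\mathbb P_z$, $z=(x,t)$, let $X$ solve
$$
dX_\tau=\sqrt{2A(Z_\tau)}\,dW_\tau,\qquad X_0=x,\qquad Z_\tau=(X_\tau,t-\tau).
$$
Then $Z$ is a Markov process and $X_\tau$ has density $\Gamma_A(x,t;\cdot,t-\tau)$. The expectation of a bounded functional of the part of $Z$ below a fixed time level solves (\ref{eq}) above that level, as a function of $z$. We use the following two classical results. If $U\ge0$ solves (\ref{eq}) for times greater than $t-r^2/\lambda$, where $\lambda\ge1$, then Harnack's inequality \cite{KS} gives
\begin{equation}\label{har}
U(x,t)\le C(d,\mu,\lambda)\,U(x',t')\quad\text{for }|x'-x|\le\lambda r,\ \ r^2/\lambda\le t'-t\le\lambda r^2 .
\end{equation}
If $\tau_*$ is the exit time of $Z$ from a closed unit cube and $G$ is a Borel subset of the cube, then Krylov's estimate \cite{K} gives
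\begin{equation}\label{kry}
\E_z\int_0^{\tau_*}\one_G(Z_\tau)\,d\tau\le C|G|^{1/(d+1)}.
\end{equation}

Put $f(\tau)=A(Z_\tau)$ and $f_I=\fint_If$. We measure the oscillation of $f$ on an interval $I$ by the $H^{3/4}$ distance of its primitive from the affine functions:
$$
\omega(I)^2=\inf_{B}\ |I|^{-3/2}\iint_{I\times I}\Big|\int_\tau^{\tau'}(f-B)\Big|^2\frac{d\tau\,d\tau'}{|\tau-\tau'|^{5/2}},
$$
where $B$ runs over constant matrices. Here and below we use the Hilbert--Schmidt norm. Clearly $\omega(I)\le C$, and $\omega(J)\le(|I|/|J|)^{3/4}\omega(I)$ for $J\subset I$. We also set
$$
\|H\|_I^2=\fint_I|H|^2+|I|^{-1/2}\iint_{I\times I}\frac{|H(\tau)-H(\tau')|^2}{|\tau-\tau'|^{3/2}}\,d\tau\,d\tau' .
$$

\begin{lemma}\label{L-omega}
For every path,
\begin{gather}
\Big|\int_I(f-f_I):H\Big|\le C|I|\,\omega(I)\,\|H\|_I,\label{dual}\\
\omega(J)+|f_J-f_I|\le C\omega(I)\qquad\text{if }J\subset I\text{ and }|J|\ge|I|/4,\label{sub}\\
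\sum_{k\ge0}\int_0^1\omega([\tau,\tau+4^{1-k}])^2\,d\tau\le C.\label{plan}
\end{gather}
\end{lemma}

\begin{proof}
Take $I=[0,1]$ and let $B$ be a minimizer. The primitive of $f-B$ with mean zero has an extension to $\R$ with $H^{3/4}$ norm at most $C\omega(I)$. Extension by zero is bounded from $H^{1/4}(I)$ to $H^{1/4}(\R)$. Hence $|\int_I(f-B):H|\le C\omega(I)\|H\|_I$. Taking for $H$ a constant matrix times $\one_I$ or $\one_J$ gives $|f_I-B|+|f_J-B|\le C\omega(I)$. This proves (\ref{dual}) and (\ref{sub}).

For (\ref{plan}) replace $f$ by $f\one_{[0,5]}$ and use $B=f_I$. For the function $e^{i\xi\tau}$ and an interval of length $s$, the resulting double integral, with its factor $s^{-3/2}$, is at most $C\min(|s\xi|^2,|s\xi|^{-1/2})$. By Plancherel's theorem,
$$
\int_\R\omega([\tau,\tau+s])^2\,d\tau\le C\int_\R|\hat f(\xi)|^2\min\big(|s\xi|^2,|s\xi|^{-1/2}\big)\,d\xi .
$$
Now sum over $s=4^{1-k}$.
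\end{proof}

The next lemma transfers (\ref{plan}) from the path to Lebesgue measure. Let
$$
e(z,T)=\big(\E_z\,\omega([T/4,T])^2\big)^{1/2}.
$$

\begin{lemma}\label{L-carl}
The function $(z,r)\mapsto e(z,r^2)^2$ has Carleson norm at most $C$.
\end{lemma}

\begin{proof}
For a dyadic cube $K$ of side $r$, put $m(K)=\inf_{z'\in K}\E_{z'}\,\omega([0,4r^2])^2$. Given $z=(x,t)$ and $r=2^{-k}$, let $K$ be the cube of side $r$ that contains $(x,t+2r^2)$. The function
$$
U(z')=\E_{z'}\,\omega\big([r^2/4,r^2]+t'-t\big)^2
$$
is a nonnegative solution for $t'>t-r^2/4$, and $U(z)=e(z,r^2)^2$. For $z'\in K$ we have $r^2\le t'-t\le3r^2$, so the interval above lies in $[0,4r^2]$. By (\ref{har}), $e(z,r^2)^2\le Cm(K)$. In view of scale invariance, it is therefore enough to prove
\begin{equation}\label{mK}
\sum_{K\subset K_0}m(K)|K|\le C|K_0|\qquad\text{for every dyadic cube }K_0 .
\end{equation}

Let $S=\sum_{K\subset K_0}m(K)\one_K$. We claim that $G=\{z\in K_0:S(z)\le C_0\}$ has measure at least $c|K_0|$ if $C_0$ is large. Assume that $K_0$ has side $1$, start $Z$ at the center of its top face, and let $\tau_*\le1$ be the exit time from $\overline{K_0}$. By the Markov property and (\ref{plan}),
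$$
\E\int_0^{\tau_*}S(Z_\tau)\,d\tau\le\E\sum_{k\ge0}\int_0^1\omega([\tau,\tau+4^{1-k}])^2\,d\tau\le C .
$$
Doob's maximal inequality gives $\E\tau_*\ge c$. So for large $C_0$, the expected time spent in $G$ before $\tau_*$ is at least $c/2$. The claim follows from (\ref{kry}).

We conclude by the usual John--Nirenberg argument. Set $m(K)=0$ for all but finitely many cubes, and let $\Theta<\infty$ be the best constant in (\ref{mK}) for the truncated sequence. Consider the maximal cubes $K'\subset K_0$ with $\sum_{K'\subset K\subset K_0}m(K)>C_0$. They are disjoint from $G$, so their subcubes contribute at most $\Theta(1-c)|K_0|$ to (\ref{mK}). The other cubes contribute at most $C_0|K_0|$. Hence $\Theta\le C_0/c$, independently of the truncation.
\end{proof}

\section{\bf Proof of Theorem \ref{T3}}

Fix $z=(x,t)$ and $T=r^2$, and write $\|\cdot\|_2$ for the norm of $L^2(\mathbb P_z)$. For $i\in\mathbb Z$ let
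$$
I_i=[2^{i-1}T,2^iT],\qquad Y_i=f_{I_i},\qquad e_i=e(z,2^iT).
$$
By (\ref{sub}),
\begin{equation}\label{Yi}
\|\omega(I_i)\|_2+\|Y_i-Y_{i-1}\|_2\le Ce_i .
\end{equation}
We take $\bar A=\E_zY_0$, so that $\mu I\le\bar A\le\mu^{-1}I$. The averages $Y_i$ vary slowly with $i$, while the diffusion tends to forget its past. This forces $Y_0$ to be nearly deterministic.

\begin{lemma}\label{L-var}
We have $\E_z|Y_0-\bar A|\le C\sum_{i\ge1}2^{-i/2}e_i$.
\end{lemma}

\begin{proof}
Let $i\ge2$, $\tau_i=3\cdot2^{i-3}T$ and $\Omega_i=\{|X_T-x|^2\le2d\mu^{-1}2^iT\}$. By Chebyshev's inequality, $\mathbb P_z(\Omega_i^c)\le2^{-i}$. Let $B_i$ be the mean of $Y_i$ for the diffusion restarted from $X_{\tau_i}=x$; it is not random. For a constant matrix $B$, let $U_B(y,\tau)$ be the mean of $|Y_i-B|^2$ for the diffusion restarted from $X_\tau=y$. In the variables $(y,t-\tau)$, this is a nonnegative solution for $\tau<2^{i-1}T$. Both $\tau_i-T$ and $2^{i-1}T-\tau_i$ are at least $2^{i-3}T$. So on $\Omega_i$, (\ref{har}) and Jensen's inequality give
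$$
|B-B_i|^2\le U_B(x,\tau_i)\le C\,U_B(X_T,T).
$$
We substitute $B=Y_0$ and use the Markov property at time $T$. With $d_i=e_1+\dots+e_i$, (\ref{Yi}) gives
$$
\|(Y_0-B_i)\one_{\Omega_i}\|_2\le C\|Y_i-Y_0\|_2\le Cd_i .
$$
Since $\Omega_2\subset\Omega_i$ and $\mathbb P_z(\Omega_2)\ge3/4$, it follows that $|B_i-B_2|\le Cd_i$. The Cauchy--Schwarz inequality on $\Omega_2$ and on the sets $\Omega_i\setminus\Omega_{i-1}$ now yields $\E_z|Y_0-B_2|\le C\sum_{i\ge2}2^{-i/2}d_i$. Finally, $\E_z|Y_0-\bar A|\le2\E_z|Y_0-B_2|$.
\end{proof}

\begin{proof}[\bf Proof of (\ref{lin})]
Let $\|\nabla g\|_\infty\le1$, and let $V$ solve $\partial_\tau V+\bar A:\nabla^2V=0$ for $\tau<T$, with $V(\cdot,T)=g$. Then $|\nabla^kV|\le C_k(T-\tau)^{(1-k)/2}$ for $k\ge1$. Put $H(\tau)=\nabla^2V(X_\tau,\tau)$. By It\^o's formula,
\begin{equation}\label{ito}
\int_{\R^d}(\Gamma_A-\Gamma_{\bar A})(x,t;y,t-T)\,g(y)\,dy=\E_z\int_0^T(f-\bar A):H\,d\tau .
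\end{equation}
For $j\ge1$ let $J_j=[T-2^{-j}T,T]$, so that $J_1=I_0$. We partition $(0,T)$ into the intervals $I_i$, $i\le-1$, and the left halves of the $J_j$. Let $I$ be one of these intervals and $s=\operatorname{dist}(I,T)$. Then $|I|\le s$, and for $\tau,\tau'\in I$,
$$
|H(\tau)|\le Cs^{-1/2},\qquad\E_z|H(\tau)-H(\tau')|^2\le Cs^{-2}|\tau-\tau'| .
$$
Thus $\E_z\|H\|_I^2\le C/s$. By (\ref{dual}), the contribution of $I$ to (\ref{ito}) is at most
$$
C|I|s^{-1/2}\big(\|\omega(I)\|_2+\E_z|f_I-\bar A|\big).
$$
The factor $|I|s^{-1/2}$ is at most $C2^ir$ for $I=I_i$, and at most $C2^{-j/2}r$ for the left half of $J_j$. We connect $f_I$ to $Y_0$ through $I_i,\dots,I_0$ or through $J_j,\dots,J_1$, using (\ref{Yi}) or (\ref{sub}). Summing and applying Lemma \ref{L-var}, we obtain
\begin{equation}\label{gam}
\gamma(z,\sqrt T)\le C\sum_{i\in\mathbb Z}2^{-|i|/2}e(z,2^iT)+C\sum_{j\ge1}2^{-j/2}\|\omega(J_j)\|_2 .
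\end{equation}

We estimate each term in $L^2$ with respect to $|D_R|^{-1}dz\,dT/T$ on $D_R(z_0)\times(0,R^2)$. By Lemma \ref{L-carl} and the bound $e\le C$, the norm of $e(z,2^iT)$ is at most $C(1+|i|)^{1/2}$. For $T\in[T_0/2,T_0]$ we have $J_j\subset[T_0/4,T_0]$. A given $\tau$ lies in $J_j$ only for a set of such $T$ of $dT/T$-measure at most $C2^{-j}$. Using the minimizer $B$ of the larger interval, we get for every path
$$
\int_{T_0/2}^{T_0}\omega(J_j)^2\,\frac{dT}T\le C\,2^{3j/2}\,2^{-j}\,\omega([T_0/4,T_0])^2 .
$$
Take expectations, sum over $T_0=2^{-k}R^2$ and apply Lemma \ref{L-carl} with the radii $R$ and $\sqrt2R$. This shows that the norm of $\|\omega(J_j)\|_2$ is at most $C2^{j/4}$. Both series in (\ref{gam}) therefore converge in norm, which proves (\ref{lin}).
\end{proof}

\begin{proof}[\bf Optimality of the exponent]
Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $[3/4,5/4]$ and $\chi=0$ outside $[2/3,4/3]$. Fix a small $\delta$, and let $N=\lfloor\delta^{-2}/100\rfloor$. For a large integer $\lambda$ put $r_k=\lambda^{-k}$, and define $2\pi$-periodic functions on $\R$ by
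$$
m_0=1,\qquad m_k(y)=m_{k-1}(y)+\delta\chi(m_{k-1}(y))\sin(y/r_k),\qquad1\le k\le N .
$$
Then $1/2\le m_k\le3/2$, so $A(x,t)=m_N(x_1)^{-1}I$ is admissible for $\mu\le1/2$. Also $|m_k'|\le C_N/r_k$. Integration by parts shows that the mean of $(m_k-1)^2$ is at most $k\delta^2+C_N/\lambda$. So for large $\lambda$ and each $k$, the set of $x_1$ with
\begin{equation}\label{set}
|m_{k-1}(x_1)-1|\le1/4\qquad\text{and}\qquad|\cos(x_1/r_k)|\ge1/2
\end{equation}
has density at least $1/3$.

Fix such an $x_1$, and put $a_0=1/m_{k-1}(x_1)$ and $\vartheta=x_1/r_k$. The first coordinate of $(X_{r_k^2\tau}-x)/r_k$ is a diffusion with generator $m_N(x_1+r_ky)^{-1}\partial_y^2$. As $\lambda\to\infty$, the primitive of
$$
m_N(x_1+r_ky)-\big(a_0^{-1}+\delta\sin(\vartheta+y)\big)
$$
tends to zero locally uniformly in $y$, and uniformly in $x_1$. A diffusion with generator $m^{-1}\partial_y^2$ is a Brownian motion time-changed by the integral of its local time against $m\,dy$. Its law therefore depends continuously on $m\in L^\infty(\R;[1/2,3/2])$ in the weak-$*$ topology. So, with an error that vanishes uniformly as $\lambda\to\infty$, we may consider instead the diffusion $\xi$ started at $0$ with generator $a(y)\partial_y^2$, where
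$$
a(y)=\big(a_0^{-1}+\delta\sin(\vartheta+y)\big)^{-1}=a_0-\delta a_0^2\sin(\vartheta+y)+O(\delta^2).
$$
It\^o's formula gives $\E\cos(\vartheta+2\xi_\tau)=e^{-4a_0\tau}\cos\vartheta+O(\delta)$. Applied to $e^{-a_0(T-\tau)}\sin\xi_\tau$ with $1\le T\le4$, it then gives
$$
\E\sin\xi_T=\frac{\delta a_0^2\cos\vartheta}2\int_0^Te^{-a_0(T-\tau)}\big(1-e^{-4a_0\tau}\big)\,d\tau+O(\delta^2).
$$
Thus $|\E\sin\xi_T|\ge c\delta$. The function $g(y)=r_k\sin((y_1-x_1)/r_k)$ has integral zero against every $\Gamma_{\bar A}(x,t;\cdot,s)$. Hence, for large $\lambda$, we have $\gamma(z,r)\ge c\delta$ whenever (\ref{set}) holds and $r_k\le r\le2r_k$. It follows that
$$
\int_0^{2\pi}\fint_{D_{2\pi}(0)}\gamma(z,r)^p\,dz\,\frac{dr}r\ge cN\delta^p\ge c\,\delta^{p-2},
$$
which is unbounded as $\delta\to0$ if $0<p<2$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{C1}]
By stationarity, the laws of $\alpha(z,r)$, $\beta(z,r)$, $\gamma(z,r)$ and $N_\delta(z,R)$ do not depend on $z$. Take expectations in Theorems \ref{T1}, \ref{T2} and \ref{T3} with $R=2^m$, and let $m\to\infty$. Since $\alpha$ and $\beta$ are bounded, one exponent $q$ serves for all the estimates.
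\end{proof}

\end{document}
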